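# Asymptotic enumeration of triangulations, maps and Hurwitz covers in every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor $1+o(1)$, the numbers of rooted triangulations, rooted maps and connected simple Hurwitz covers when the size tends to infinity and the genus is arbitrary. For genus proportional to the size, we obtain for triangulations an equivalent of the form conjectured by Elvey Price, Fang, Louf and Wallner. Previously this number was known only up to a factor $e^{o(n)}$. The starting point is Pandharipande's use of the Toda equation as a recursion in the degree that treats all genera at once.

## 1. Introduction

All surfaces are connected and oriented. Loops and multiple edges are allowed. We consider three models in genus $g$.

- **(T)** $\tau(n,g)$ is the number of rooted triangulations with $2n$ faces.
- **(M)** $Q(n,g)$ is the number of rooted maps with $n$ edges.
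- **(H)** $H_{g,n}$ is the simple Hurwitz number of degree $n$: it is $1/n!$ times the number of transitive factorizations of the identity of $S_n$ into $2g+2n-2$ transpositions.

Put $v=n+2-2g$. It counts vertices in (T), and vertices plus faces in (M).

### 1.1 Previous results

For fixed $g$, asymptotic equivalents are known in all three models [Gao, BC, CGMPS, DYZ]. For growing genus, the best results we know are the following.

- Budzinski and Louf [BL1] determined $\tau(n,g)$ up to a factor $e^{o(n)}$ when $g/n$ converges. Their work [BL2] gives the corresponding ratio limits for bipartite quadrangulations, hence for $Q(n,g)$.
- Chapuy, Louf and Walsh [CLW] estimated *possibly disconnected* Hurwitz numbers in linear genus, up to subexponential factors.
- Louf and Teyssier [LT] treated very high genus. Their theorem gives $H_{g,n}\sim 2\binom n2^{2g+2n-2}/n!^2$ when $2g/n-\log n\to\infty$.
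- True equivalents in linear genus are known for one-face maps [ACCR, EFLW] and one-part monotone Hurwitz numbers [BaL]. These numbers satisfy *linear* recurrences.

Elvey Price, Fang, Louf and Wallner left the quadratic case open. They conjectured [EFLW, Conjecture 27] an equivalent
$$\tau(n,g)\sim \frac{1}{4(3\pi)^{3/2}}\,n^{2g-5/2}e^{nf(g/n)}J(g/n)\qquad\text{for } g/n\to\theta\in(0,\tfrac12).$$

### 1.2 New results

In each model we define functions $z$ and $\theta$ of $x\in(0,\infty)$.

**(T)** For $0<h<1/4$,
$$x=\frac{(1+8h)\sqrt{1-4h}}{6h},\qquad z=\frac h{(1+8h)^{3/2}},\qquad \theta=\frac12-\frac1x\operatorname{artanh}\sqrt{1-4h}.$$

**(M)** For $0<r<1$,
$$x=\frac{2\sqrt{3r(2+r)}}{1-r^2},\qquad z=\frac{1-r^2}{12},\qquad \theta=\frac12-\frac2x\operatorname{artanh}\sqrt{\frac{3r}{2+r}}.$$

**(H)**
$$y=\Big(\frac{x/2}{\sinh(x/2)}\Big)^2,\qquad z=ye^{-y},\qquad \theta=\frac y2+\frac x4\coth\frac x2-1.$$

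By Lemma 4 below, $x\mapsto\theta$ is an increasing bijection onto $(0,\frac12)$ in (T) and (M), and onto $(0,\infty)$ in (H). Given $(n,g)$, determine all parameters by $\theta=g/n$, and put
$$E(n,g)=z^{-n}\Big(\frac n{ex}\Big)^{2g}.$$

**Theorem 1.** *Suppose $g\to\infty$ and $v/\log n\to\infty$. Then, with the parameters of the respective models,*
$$\tau(n,g)\sim\frac1{4(3\pi)^{3/2}}\cdot\frac{(1-4h)(1+8h)^{5/2}}{h^{3/2}\sqrt{(1-2\theta)(1-4h)^2-12\theta h}}\;n^{-5/2}E(n,g),$$
$$Q(n,g)\sim\frac{2\sqrt3}{\pi^{3/2}}\cdot\frac{r(2+r)}{(1-r)(1+r)^2\sqrt{r^2(2+r)-\theta(1+r+3r^2+r^3)}}\;n^{-5/2}E(n,g).$$

The first formula has the conjectured form, with $f=-\log z-2\theta\log(ex)$ and with $J$ equal to the second fraction. It holds on a larger range than conjectured.

**Theorem 2.** *Suppose $g\to\infty$ and $g\le n^{6/5}$. Then*
$$H_{g,n}\sim\frac{(2g+2n-2)!}{2\pi^{3/2}}\sqrt{\frac{x\,y(1-y)}{\theta'(x)}}\;n^{-7/2}E(n,g).$$

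These are the main results. The remaining range for maps follows from the character method of Gamburd [Gam] and Chmutov–Pittel [CP], who studied the typical case $v\approx\log n$ of random gluings.

**Theorem 3.** *Suppose $n\to\infty$ and $v=O(\log n)$, with $v\ge1$ in (T) and $v\ge2$ in (M). Then*
$$\tau(n,g)\sim\sqrt{\frac2{\pi n}}\Big(\frac{6n}e\Big)^n\frac{(\log 6n)^{v-1}}{(v-1)!\;\Gamma\big(1+\frac v{\log n}\big)},$$
$$Q(n,g)\sim\frac{\sqrt2}n\Big(\frac{2n}e\Big)^n\frac{(2\log 2n)^{v-2}}{(v-2)!\;\Gamma\big(1+\frac v{2\log n}\big)^2}.$$

Together with the fixed-genus results and [LT], these theorems cover every regime with $n\to\infty$ in all three models.

### 1.3 Method

Pandharipande [P] showed that the Toda equation determines Hurwitz numbers degree by degree, through a recursion with positive coefficients in which the genus variable $\epsilon$ is just a parameter. We keep $\epsilon$ as a small real number and follow the recursion in the size $n$.

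Fixed-genus asymptotics describe the solution when $n$ is of order $\epsilon^{-4/5}$. Beyond that scale, the smaller factor in each quadratic term can be replaced by its genus-zero part. The recursion becomes essentially linear, and positivity gives a maximum principle. A local limit theorem then recovers the individual genera.

Comparing a positive recurrence with an approximate solution is also the strategy of [EFLW]. Our approximate solution is a WKB ansatz, in the spirit of the instanton calculations of [MSW].

Throughout, $c$ and $C$ denote positive constants that may change from line to line.

## 2. Known inputs

Define $a_n=a_n(\epsilon)=\sum_g a_{n,g}\epsilon^{2g}$ as follows.

- (H): $a_{n,g}=n^2H_{g,n}/(2g+2n-2)!$, so that $a_1=1$.
- (T): $a_1=\frac12$, $a_2=2$, and $a_{n+2,g}=(3n+2)\tau(n,g)$ for $n\ge1$.
- (M): $a_1=\frac23$, $a_2=1$, and $a_{n+2,g}=(2n+1)Q(n,g)$ for $n\ge1$.

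**Recurrences.** Let
$$P(u)=\frac{2\cosh u-2}{u^2}=\int_{-1}^1(1-|w|)e^{uw}\,dw .$$
Pandharipande's equation [P], proved by Okounkov [O], reads $\sum a_nq^n=q\exp\big(\sum P(k\epsilon)a_kq^k\big)$. Differentiating as in [DYZ] gives
$$(n-1)a_n=\sum_{k=1}^{n-1}kP(k\epsilon)\,a_ka_{n-k}.\tag{1}$$

The recurrences of Goulden–Jackson [GJ] for (T) and Carrell–Chapuy [CC] for (M) take the form
$$a_n=d_n\Big(\sum_{k=1}^{n-1}a_ka_{n-k}+\beta_n\epsilon^2a_{n-2}\Big)\qquad(n\ge3).\tag{2}$$
Write $d_n=d_\infty(1-\mu/n+O(n^{-2}))$ and $d_\infty\beta_n=bn^2(1-\nu/n+O(n^{-2}))$. The values are:

| | $d_n$ | $\beta_n$ | $d_\infty$ | $b$ | $\mu$ | $\nu$ |
|---|---|---|---|---|---|---|
| (T) | $4(3n-4)/(n-1)$ | $(n-2)(3n-8)$ | $12$ | $36$ | $1/3$ | $14/3$ |
| (M) | $3(2n-3)/(n-1)$ | $(n-3)(2n-5)/3$ | $6$ | $4$ | $1/2$ | $11/2$ |

**Fixed genus** [BC, Gao, BGR, DYZ]. Let $t_g$ be the map asymptotics constants, with $t_0=2/\sqrt\pi$. For each fixed $g$,
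$$a_{n,g}\sim a_*\frac{t_g}{t_0}\,\gamma^g\,n^{(5g-3)/2}\rho^{-n},\tag{3}$$
where

| | $\rho$ | $\gamma$ | $a_*$ |
|---|---|---|---|
| (T) | $1/(12\sqrt3)$ | $\sqrt6$ | $3\rho^2\sqrt{6/\pi}$ |
| (M) | $1/12$ | $1$ | $4\rho^2/\sqrt\pi$ |
| (H) | $1/e$ | $\sqrt2$ | $1/\sqrt{2\pi}$ |

In terms of the Painlevé I coefficients $c_g=-1,2,98,\dots$ of [DYZ], one has $t_g=4c_g/\big(192^g\,\Gamma(\frac{5g-1}2)\big)$. In particular, (3) gives $a_{k,0}\asymp k^{-3/2}\rho^{-k}$ for all $k\ge1$.

**Growth of $t_g$** ([BGR], with the constant evaluated in [GLM] using [K]). One has
$$96^{-g}c_g\sim\frac{3^{1/4}}{2\pi^{3/2}}\Big(\frac{8\sqrt3}5\Big)^{1/2-2g}\Gamma\big(2g-\tfrac12\big),\qquad\text{equivalently}\qquad t_g\sim\frac{\sqrt{30}}{\pi^{3/2}}\Big(\frac e{1440g}\Big)^{g/2}.$$
It follows that
$$\mathcal F(\zeta):=\sum_{g\ge0}\frac{t_g}{t_0}\zeta^g\sim\frac{\zeta}{\sqrt{48\pi}}\,e^{\zeta^2/2880}\qquad(\zeta\to+\infty).\tag{4}$$
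Indeed, in Laplace's method the terms peak at $g_*=\zeta^2/1440$, with Gaussian variance $2g_*$.

## 3. An approximate solution

In Sections 3 and 4 we have $0<\epsilon\le1$ and $x=n\epsilon$. Put
$$s(x)=\log\frac\rho{z(x)},\qquad \alpha=\min(1,x)^4,\qquad \omega=\begin{cases}1&\text{in (T), (M)},\\ 1+x&\text{in (H)}.\end{cases}$$

For $n\ge5$, pair the terms $k$ and $n-k$ in (1) or (2):
$$a_n=\sum_{1\le k\le n/2}K_{n,k}\,a_ka_{n-k}.\tag{5}$$
Here and in all weights derived from (5), a term with $k=n/2$ is halved.

In (T) and (M), the kernel and its expansion coefficients are
$$K_{n,k}=d_n\Big(2+\mathbf 1_{k=2}\frac{\beta_n\epsilon^2}{a_2}\Big),\qquad \kappa_k=2d_\infty+\mathbf 1_{k=2}\frac{bx^2}{a_2},\qquad \ell_k=-\mu\kappa_k-\mathbf 1_{k=2}\frac{\nu bx^2}{a_2}.$$
In (H) they are
$$K_{n,k}=\frac{kP(k\epsilon)+(n-k)P(x-k\epsilon)}{n-1},\qquad\kappa_k=P(x),\qquad \ell_k=P(x)+k\big(1-P(x)-xP'(x)\big).$$

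Since $0\le P',P''\le P$ on $[0,\infty)$, Taylor's formula gives, in all three models,
$$1\le K_{n,k}\le C\kappa_k,\qquad|\ell_k|\le C\kappa_k\omega k,\qquad K_{n,k}=\kappa_k+\frac{\ell_k}n+O\Big(\kappa_k\frac{\omega^2k^2}{n^2}\Big).\tag{6}$$
These imply $|K_{n,k}-\kappa_k|\le C\kappa_k\omega k/n$.

Define, with sums over all $k\ge1$,
$$p_k=\kappa_ka_{k,0}z^k,\qquad m_j=\sum k^jp_k,\qquad L=\sum\ell_ka_{k,0}z^k .$$
The amplitude $A(x)$ is, in (T), (M) and (H) respectively,
$$\frac{\sqrt3\,h^{3/2}}{2\pi(1+8h)^2\sqrt{m_1}},\qquad\frac{(1-r)^2(1+r)\sqrt{2+r}}{72\sqrt3\,\pi\sqrt{m_1}},\qquad\frac{\sqrt{y(1-y)}}{2\pi}.$$
Finally, let $\Phi(x)=\frac1x\int_0^xs(u)\,du$ and $V(x)=x\theta'(x)$.

**Lemma 4.**

(a) *We have $\sum p_k=1$ and $m_1\,xA'/A=\frac12m_2\,xs'+L$.*

(b) *We have $2\theta=s-\Phi=x\Phi'$ and $V=\frac12xs'-\theta>0$.*

(c) *As $x\to0$,*
$$s\sim\frac{\gamma^2x^4}{576},\qquad \theta\sim\tfrac25s,\qquad V\sim\tfrac85s,\qquad A\sim\frac{a_*\gamma}{\sqrt{48\pi}}\,x.$$
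*As $x\to\infty$, we have $z\asymp1/x$ and $\frac12-\theta\sim V\sim c\,x^{-1}\log x$ in (T) and (M), and $\theta\sim V\sim x/4$ in (H). For all $x>0$,*
$$c\alpha\le xs'\le C\omega\alpha,\qquad|x^2s''|\le C\omega\alpha,\qquad A\le Cx,\qquad|x^j(\log A)^{(j)}|\le C\omega\quad(j=1,2).\tag{7}$$

*Proof.* Let $F(z)=\sum a_{k,0}z^k$ and $D=z\,d/dz$. Since $x\,d/dx=-xs'D$, the second identity in (a) is equivalent to
$$D\log A=-\frac{m_2}{2m_1}-\frac L{m_1xs'}.\tag{8}$$

*(a), model (H).* Here $F=ze^F$, so $F=y=1/P(x)$ and $\sum p_k=1$. From $Dy=y/(1-y)$ we get
$$m_1=\frac1{1-y},\qquad m_2=\frac1{(1-y)^3},\qquad L=-\frac{xs'}{(1-y)^2}.$$
Both sides of (8) equal $(1-2y)/(2(1-y)^2)$.

*(a), models (T) and (M).* Let $\Delta=1-2d_\infty F$. At $\epsilon=0$, recurrence (2) says that $\Delta\,DF=F-16F^2$ in (T), and $\Delta\,DF=F-9F^2-z^2/3$ in (M). Substitution verifies the solutions below, where $m_1=2\Delta-D\Delta$:
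$$\begin{aligned}
\text{(T)}\quad&\Delta=\frac{1-4h}{1+8h},& m_1&=\frac{2\big((1-4h)^2+6h\big)}{(1-4h)(1+8h)},\\
\text{(M)}\quad&\Delta=\frac{r(2+r)}3,& m_1&=\frac{1+r+3r^2+r^3}{3r}.
\end{aligned}\tag{9}$$
In both cases $\Delta=bx^2z^2$, which is the identity $\sum p_k=1$. It also shows that $x$ is a decreasing bijection from $z\in(0,\rho)$ onto $(0,\infty)$. It yields the expression $m_1=2\Delta-D\Delta$ just used, together with
$$xs'=2\Delta/m_1,\qquad m_2=4\Delta-D^2\Delta=Dm_1+2m_1,\qquad L=-\mu-\nu\Delta .$$
Thus (8) becomes
$$D\log(A\sqrt{m_1})=\frac\nu2-1+\frac\mu{2\Delta}.$$
In (T) this holds because $A\sqrt{m_1}$ is proportional to $z^{4/3}h^{1/6}$ and $D\log h=1/\Delta$. In (M), $A\sqrt{m_1}$ is proportional to $z^{7/4}\tilde h^{1/4}$, where $\tilde h=(1-r)(2+r)^2/(1+r)^3$ satisfies $D\log\tilde h=1/\Delta$.

*(b).* In (T), (M) and (H) respectively, $xs'$ equals
$$\frac{(1-4h)^2}{(1-4h)^2+6h},\qquad 2\Big(1+\frac{1+r+r^2}{r^2(2+r)}\Big)^{-1},\qquad(1-y)\Big(x\coth\frac x2-2\Big).$$
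Each is strictly increasing in $x$. Differentiating the definitions in §1.2 gives $(2x\theta)'=xs'$. Hence $2\theta=\frac1x\int_0^xus'(u)\,du$. Integration by parts gives $2\theta=s-\Phi$, and monotonicity gives $2\theta<xs'$.

*(c).* Near $x=0$ the parameters are analytic in $x^2$, with $1-4h\sim x^2/4$, $r\sim x^2/24$ and $1-y\sim x^2/12$. So $s/x^4$ and $A/x$ are analytic there, with the stated values at $0$.

Near infinity, $h$ and $1-r$ are analytic in $1/x$ with a simple zero. Hence $xz$ is analytic and nonzero at infinity, as is $x^{3/2}A$ in (T) and $x^2A$ in (M). In (H), use $\log y=2\log x-x-2\log(1-e^{-x})$. The assertions follow from these descriptions and the formulas for $\theta$. ∎

Our approximate solution is
$$\Omega_n=\epsilon A(n\epsilon)\,\rho^{-n}e^{\Psi_n},\qquad\Psi_n=\int_0^ns(u\epsilon)\,du=n\Phi(x).$$

## 4. The genus generating function

Put $\zeta_n=\epsilon^2n^{5/2}$, so that $\zeta_n^2=nx^4$, and let $R_n=a_n/\Omega_n$. In (H), call $n$ *admissible* if $x\le n^{1/4}$, that is, $n\le\epsilon^{-4/3}$. In (T) and (M), every $n$ is admissible.

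**Theorem 5.** *If $\epsilon\to0$ and $\zeta_n\to\infty$ with $n$ admissible, then $R_n\to1$.*

### 4.1 The initial window

**Lemma 6.** *There is a constant $B_1$ such that, for each fixed $Z\ge1$:*

(i) *for all sufficiently small $\epsilon$, we have $a_n\le a_{n,0}\exp\big(B_1(\zeta_n+\zeta_n^2)\big)$ whenever $\zeta_n\le Z$;*

(ii) *as $\epsilon\to0$, we have $R_n=\mathcal R(\zeta_n)+o(1)$ uniformly for $1\le\zeta_n\le Z$, where*
$$\mathcal R(\zeta)=\frac{\sqrt{48\pi}}{\gamma\zeta}\,e^{-\gamma^2\zeta^2/2880}\,\mathcal F(\gamma\zeta).$$

*Proof.* (i) Let $\varphi_n=B_1(\zeta_n+\zeta_n^2)$ with $B_1\ge1$ large, and use induction on $n$. For $n\le4$ the claim follows from $a_n/a_{n,0}=1+O(\epsilon^2)$.

Let $n\ge5$. For small $\epsilon$, the condition $\zeta_n\le Z$ implies $x\le1$ and $\varphi_n\le n/2$, because $x=\epsilon^{1/5}\zeta_n^{2/5}$ and $\zeta_n/n=\epsilon^{4/5}\zeta_n^{3/5}$. The weights
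$$w_k=K_{n,k}|_{\epsilon=0}\;\frac{a_{k,0}a_{n-k,0}}{a_{n,0}}$$
sum to $1$ and satisfy $w_k\ge ck^{-3/2}$. Also $K_{n,k}\le(1+Cx^2)K_{n,k}|_{\epsilon=0}$.

Since $\varphi_n/n^2$ is increasing, $\varphi_k+\varphi_{n-k}\le(1-k/n)\varphi_n$ for $k\le n/2$. Thus (5) and the induction hypothesis give
$$\frac{a_n}{a_{n,0}}e^{-\varphi_n}\le(1+Cx^2)\Big(1-\sum_kw_k\big(1-e^{-k\varphi_n/n}\big)\Big).$$
The terms with $k\le n/(2\max(1,\varphi_n))$ contribute to the sum at least
$$c\,n^{-1/2}\min(\varphi_n,\sqrt{\varphi_n})\ \ge\ c\sqrt{B_1}\,\zeta_nn^{-1/2}=c\sqrt{B_1}\,x^2 .$$
Here $c$ and $C$ do not depend on $B_1$ or $Z$. Choosing $B_1$ with $c\sqrt{B_1}\ge C$ completes the induction.

(ii) Regard $a_n/a_{n,0}$ as a power series in $\zeta=\zeta_n$. Its coefficients are nonnegative, and by (3) they converge as $n\to\infty$ to those of $\mathcal F(\gamma\zeta)$. By (i), its value at $2Z$ stays bounded. It therefore converges uniformly on $[0,Z]$.

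For $1\le\zeta_n\le Z$ and $\epsilon\to0$ we have $n\to\infty$ and $x\to0$. Lemma 4(c) gives $\Omega_n/a_{n,0}\sim\gamma\zeta_ne^{\gamma^2\zeta_n^2/2880}/\sqrt{48\pi}$, and (ii) follows. ∎

By (4), $\mathcal R(\zeta)\to1$ as $\zeta\to\infty$. So $R_*=1+\sup_{\zeta\ge1}\mathcal R(\zeta)$ is finite and at least $2$. Fix a constant $B$ such that, for small $\epsilon$, the inequality
$$0\le a_k-a_{k,0}\le B\,\epsilon^2k\,\rho^{-k}e^{\Psi_k}\tag{10}$$
holds whenever $\zeta_k\le1$ or $R_k\le R_*$. This is possible by Lemma 6(i) in the first case, and by $A(x)\le Cx$ in the second. The constant $B$ depends only on the model.

### 4.2 One step of the recursion

Equation (5) reads
$$R_n=\sum_{k\le n/2}\pi_{n,k}R_{n-k},\qquad\pi_{n,k}=K_{n,k}\,a_k\,\frac{\Omega_{n-k}}{\Omega_n}>0 .$$

**Lemma 7.** *Let $\epsilon$ be small and $n\ge5$. If (10) holds for all $k\le n/2$, then*
$$\Big|\sum_k\pi_{n,k}-1\Big|\le C\delta_n,\qquad\text{where }\ \delta_n=\omega^2n^{-2}\alpha^{-3/2}.$$

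*Proof.* **Step 1: exponential decay in $k$.** For $k\le n/2$ put
$$I_k=\Psi_n-\Psi_{n-k}-\Psi_k=\int_0^k\big(s(x-u\epsilon)-s(u\epsilon)\big)du,\qquad\Lambda_k=\max\Big(1,\frac{A(x-k\epsilon)}{A(x)}\Big).$$
The integrand is nonnegative on $[0,n/2]$. By (7), it is at least $s(3x/4)-s(x/4)\ge c\alpha$ on $[0,n/4]$, and at least $s(x)-C$ on $[0,2]$.

Also $\log\Lambda_k\le C\omega k/n$. This is bounded if $\omega\le2$. Otherwise it is $O(\epsilon k)$, and $\alpha=1$. For small $\epsilon$ we conclude that
$$\frac{\Omega_{n-k}}{\Omega_n}\,\rho^{-k}e^{\Psi_k}\le\Lambda_ke^{-I_k}\le Cz^{\min(k,2)}e^{-c\alpha k}.\tag{11}$$
Moreover $\kappa_kz^{\min(k,2)}\le C$, because $P(x)z\le1$ in (H) and $bx^2z^2=\Delta\le1$ in (T) and (M).

Write $\Omega_{n-k}/\Omega_n=z^ke^{u_k}$. By (11), and because $s\ge c\alpha$,
$$p_ke^{u_k}\le Ck^{-3/2}e^{-c\alpha k}\quad(k\le n/2),\qquad p_k\le Ck^{-3/2}e^{-c\alpha k}\quad(k\ge1).\tag{12}$$

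**Step 2: replacing $a_k$ by $a_{k,0}$.** By (10) and (11), this changes $\sum\pi_{n,k}$ by at most
$$C\epsilon^2\sum_kk\,\kappa_kz^{\min(k,2)}e^{-c\alpha k}\le C\epsilon^2\alpha^{-2}.$$
This is $O(\delta_n)$ when $x\le1$, and for all $x$ in (H). In (T) and (M) only $k\ge3$ contributes, since $a_1$ and $a_2$ are constant. For such $k$ and $x\ge1$ we have $\kappa_kz^2\le Cx^{-2}$, so the change is $O(\epsilon^2x^{-2})=O(\delta_n)$.

**Step 3: Taylor expansion.** We have
$$u_k=\int_0^k\big(s(x)-s(x-u\epsilon)\big)du+\log\frac{A(x-k\epsilon)}{A(x)}.$$
By (7), $|u_k|\le C\omega k(1+\alpha k)/n$, and
$$u_k=\frac1n\Big(\frac{k^2}2xs'-k\frac{xA'}A\Big)+O\Big(\frac{\omega k^2(1+\alpha k)}{n^2}\Big).$$
Combine this with (6), (12) and $|e^u-1-u|\le u^2\max(1,e^u)$. The result is
$$K_{n,k}a_{k,0}\frac{\Omega_{n-k}}{\Omega_n}=p_k+\frac1n\Big[\ell_ka_{k,0}z^k+p_k\Big(\frac{k^2}2xs'-k\frac{xA'}A\Big)\Big]+O(\mathcal E_k),\tag{13}$$
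where
$$\mathcal E_k=\omega^2n^{-2}k^{1/2}(1+\alpha k)^2e^{-c\alpha k},\qquad\sum_{k\ge1}\mathcal E_k\le C\delta_n .$$
For $k\ge n/2$, the explicit terms on the right of (13) are themselves $O(\mathcal E_k)$, by (6) and (12). We may therefore sum them over all $k\ge1$ at a cost of $O(\delta_n)$. By Lemma 4(a), that sum is exactly $1$. ∎

### 4.3 Proof of Theorem 5

We use the barrier $U_n=\zeta_n^{-2}+n^{-1/2}$. By convexity in $n$,
$$U_{n-k}-U_n\ge k\big(5n^{-2}x^{-4}+\tfrac12n^{-3/2}\big).$$
Assume the hypotheses of Lemma 7, with $n$ admissible and $\zeta_n\ge2$. We claim that
$$\sum_k\pi_{n,k}(U_{n-k}-U_n)\ge c\,\delta_n.\tag{14}$$

If $x\le1$, then $1/\alpha\le n/4$. For $k\le1/\alpha$ we have $\Omega_{n-k}/\Omega_n\ge c\rho^k$ by (7), so $\pi_{n,k}\ge ck^{-3/2}$. Hence $\sum k\pi_{n,k}\ge c\alpha^{-1/2}$, which gives (14).

If $x\ge1$, admissibility gives $\delta_n\le4n^{-3/2}$. As $n\ge1/\epsilon$ is large, Lemma 7 gives $\sum\pi_{n,k}\ge\frac12$, and (14) follows again.

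Put $C_1=2C/c$, with $C$ from Lemma 7 and $c$ from (14). Given $\eta\in(0,\frac12)$, choose $Z\ge2$ such that $|\mathcal R-1|\le\eta/2$ on $[Z,\infty)$ and $C_1Z^{-2}\le\eta/2$. Let $n_0$ be the least integer with $\zeta_{n_0}\ge Z$. For small $\epsilon$ we have $C_1U_{n_0}\le\eta$, and Lemma 6 shows that:

- (10) holds for all $k\le2n_0$;
- $|R_n-1|\le\eta$ for $n_0\le n\le2n_0$.

We prove by induction that, for all admissible $n\ge n_0$,
$$|R_n-1|\le\eta_n:=\eta+C_1(U_{n_0}-U_n).$$
Note that $\eta\le\eta_n\le2\eta<1$. Let $n>2n_0$. The induction hypothesis gives $R_k\le2\le R_*$ for $n_0\le k<n$, so (10) holds for all $k<n$. Since $n-k\ge n_0$ for $k\le n/2$, Lemma 7 and (14) give
$$|R_n-1|\le\sum_k\pi_{n,k}\eta_{n-k}+C\delta_n\le\eta_n+2C\delta_n-C_1c\,\delta_n=\eta_n .$$
As $\eta$ was arbitrary, the theorem follows. ∎

The proof also shows that, for small $\epsilon$, (10) holds for every admissible $k$.

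## 5. Extracting the genus

**Proposition 8.** *Let $g\to\infty$. Assume $(n-2g)/\log n\to\infty$ in (T) and (M), and $g\le n^{6/5}$ in (H). With $\theta(x)=g/n$,*
$$a_{n,g}\sim\frac{xA(x)}{\sqrt{\pi V(x)}}\;n^{-3/2}E(n,g).$$

*Proof.* Set $\epsilon=x/n$. In (H) we have $x=O(n^{1/5})$. In (T) and (M), an inequality $x\ge cn$ would force $n-2g=O(\log n)$, by Lemma 4(c). So $\epsilon\to0$ in all cases. Also $\zeta_n^2=nx^4\ge cg\to\infty$. Hence Theorem 5 applies, uniformly when $\epsilon$ is multiplied by a factor in a compact subset of $(0,\infty)$.

Let $G$ be a random variable with $\mathbb P(G=j)=a_{n,j}\epsilon^{2j}/a_n(\epsilon)$, and put $\sigma^2=nV(x)/2$. After passing to a subsequence, we are in one of two cases.

- **Case I:** the model is (H), or $x$ is bounded. Then $\sigma^2\asymp g$.
- **Case II:** the model is (T) or (M), and $x\to\infty$. Then $\sigma^2\asymp\epsilon^{-1}\log x$.

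In both cases $\omega/\sigma\to0$. Constants may now depend on the bound for $x$ in Case I.

**Central limit theorem.** Fix a real $u$. By Theorem 5, Lemma 4(b) and (7),
$$\log\mathbb E\,e^{u(G-g)/\sigma}=n\int_0^{u/\sigma}\big(\theta(xe^{w/2})-\theta(x)\big)dw+O(\omega/\sigma)+o(1).$$
By Lemma 4(c), $V(x')/V(x)\to1$ uniformly as $x'/x\to1$. So the right side tends to $u^2/2$, and $(G-g)/\sigma$ converges in law to a standard Gaussian.

We show below that
$$|\mathbb E\,e^{itG}|\le Ce^{-c\sigma^2t^2}\qquad(|t|\le\pi).\tag{15}$$
Fourier inversion and dominated convergence then give $\mathbb P(G=g)\sim(2\pi\sigma^2)^{-1/2}$. Therefore
$$a_{n,g}\sim\frac{\Omega_n\,\epsilon^{-2g}}{\sqrt{\pi nV}}.$$
Since $\Psi_n=ns-2g$, this is the proposition.

**Proof of (15) in Case I.** We claim that
$$|a_j(\epsilon e^{it/2})|\le a_j(\epsilon e^{-ct^2})\qquad(j\le n).$$
In (H), this follows by induction from (1), since $|P(u)|\le P(\operatorname{Re}u)$ and $\cos(t/2)\le e^{-t^2/8}$.

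In (T) and (M), write (2) as
$$a_j=d_j\Big(\sum_{k\ne2}a_ka_{j-k}+(a_2+Y)a_{j-2}\Big),\qquad Y=\beta_j\epsilon^2=O(1).$$
The claim follows by induction from
$$|a_2+Ye^{it}|\le a_2+Y-\frac{a_2Y}{a_2+Y}(1-\cos t)\le a_2+Ye^{-2ct^2}.$$

Theorem 5 and Lemma 4 now give
$$|\mathbb E\,e^{itG}|\le\frac{a_n(\epsilon e^{-ct^2})}{a_n(\epsilon)}\le C\exp\big(-c'gt^2+C\omega t^2\big).$$
As $\omega=o(g)$, this proves (15).

**Proof of (15) in Case II.** Let $\chi_j=a_j(\epsilon e^{it/2})/a_j(\epsilon)$. Then $|\chi_j|\le1$, $\chi_1=1$, and $\chi_n=\mathbb E\,e^{itG}$. Recurrence (2) defines a decreasing Markov chain with two kinds of move from $j\ge5$:

- a *handle move* to $j-2$, with probability $d_j\beta_j\epsilon^2a_{j-2}/a_j$, carrying the factor $e^{it}$;
- an *ordinary move* to $j-k$, for $k\le j/2$, with probability $q_{j,k}=2d_ja_ka_{j-k}/a_j$, carrying the factor $\chi_k$.

Then $\chi_j$ is the expectation of the factor times the value of $\chi$ at the new position. For $j\epsilon\ge1$, Theorem 5, (10) and (11) give
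$$q_{j,k}\le\frac C{j\epsilon}e^{-ck},\qquad q_{j,1}\ge\frac c{j\epsilon}.\tag{16}$$
The lower bound uses $\Omega_{j-1}/\Omega_j\ge c\,z(j\epsilon)$.

Fix a large constant $X$. Start at $j$ with $Y:=j\epsilon\ge X$, and put $l=\lceil Y\rceil$. Stop the chain at its first position $j'\le j-2l$. For small $\epsilon$ we have $2l\le j/2$. So all moves start in $[j/2,j]$, and $j'\ge j/4$.

Consider two events:

- the chain makes $l$ handle moves;
- the chain makes $l-1$ handle moves and two ordinary moves of size $1$, in any order.

By (16), the first has probability at least $(1-C/Y)^l\ge c$. The second has probability at least $c\binom{l+1}2Y^{-2}\ge c$. Both end exactly at $j-2l$, with total factors $e^{ilt}$ and $e^{i(l-1)t}$ respectively. Adding these two contributions before taking absolute values gives
$$|\chi_j|\le\sum_m\Big(\mathbb P(j'=m)-c_0t^2\,\mathbf 1_{m=j-2l}\Big)|\chi_m|\tag{17}$$
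for some constant $c_0>0$, with all coefficients nonnegative.

Let $W_j=\epsilon^{-1}\max\big(0,\log(j\epsilon/X)\big)$, and let $k^*$ be the size of the last move. Then
$$0\le W_j-W_{j'}\le4(j-j')/Y\le16+4k^* .$$
There are at most $2l$ moves, so (16) gives $\mathbb P(k^*=k)\le Ce^{-ck}$. For a sufficiently small constant $\eta>0$, it follows that
$$\mathbb E\,e^{\eta t^2(W_j-W_{j'})}\le1+c_0t^2\qquad(|t|\le\pi).$$

We deduce by induction that $|\chi_j|\le e^{-\eta t^2W_j}$. This is trivial for $j\epsilon\le X$. For larger $j$, (17) gives
$$|\chi_j|\le e^{-\eta t^2W_j}\Big(\mathbb E\,e^{\eta t^2(W_j-W_{j'})}-c_0t^2\Big)\le e^{-\eta t^2W_j}.$$
Since $W_n\asymp\sigma^2$, this proves (15). ∎

**Proof of Theorem 2.** Substitute $A=\sqrt{y(1-y)}/(2\pi)$ and the definition of $a_{n,g}$ in Proposition 8. ∎

**Proof of Theorem 1.** We need Proposition 8 at index $n+2$. Treat $n$ as a real variable with $g$ fixed. By Lemma 4(b),
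$$\partial_n\log x=-\frac\theta{nV},\qquad\partial_n\log E(n,g)=-\log z .$$
The first quantity is $o(1)$ throughout $[n,n+2]$, since $nV\to\infty$. So $x$, $z$, $A$ and $V$ change by factors $1+o(1)$ on that interval. With $\theta(x)=g/n$ we obtain
$$a_{n+2,g}\sim\frac{xA}{z^2\sqrt{\pi V}}\;n^{-3/2}E(n,g),\qquad V=\frac{\Delta-\theta m_1}{m_1}.$$
Divide by $3n+2$ in (T) and by $2n+1$ in (M). Substituting (9) and the formulas for $x$, $z$ and $A$ gives the two stated equivalents. ∎

## 6. Proof of Theorem 3

Notation in this section is independent of Sections 2–5. Let $(m,p)=(6n,1)$ in (T) and $(m,p)=(2n,2)$ in (M).

Consider pairs $(\sigma,\iota)\in S_m^2$ in which $\iota$ has cycle type $2^{m/2}$. In (T), $\sigma$ has type $3^{m/3}$ and the pair has weight $N^{\operatorname{cyc}(\sigma\iota)}$. In (M), $\sigma$ is arbitrary and the weight is $N^{\operatorname{cyc}(\sigma)+\operatorname{cyc}(\sigma\iota)}$.

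Let $Z_n(N)$ be the total weight divided by $m!$, and let $Z_n^\circ(N)$ be the same quantity for transitive pairs. By the usual permutation encoding of maps, the number we want is $m\,[N^v]Z_n^\circ$. Put $w_n=Z_n(1)$, so that
$$w_n=\frac{(6n-1)!!}{9^n(2n)!}\sim\frac{(6n/e)^n}{\sqrt{2\pi n}}\ \text{ in (T)},\qquad w_n=(2n-1)!!\sim\sqrt2\Big(\frac{2n}e\Big)^n\ \text{ in (M)}.$$
All estimates below are uniform for $N$ in a fixed complex disc.

**Character expansion.** For $\lambda\vdash m$ of dimension $f^\lambda$, let
$$s_\lambda(N)=\frac{f^\lambda}{m!}\prod_{(i,j)\in\lambda}(N+j-i).$$
Then $N^{\operatorname{cyc}}=\sum_\lambda s_\lambda(N)\chi^\lambda$ [Mac]. Orthogonality gives $Z_n/w_n=\sum_\lambda s_\lambda(N)^p\,b_\lambda$, where
$$b_\lambda=\chi^\lambda(\sigma)\chi^\lambda(\iota)/f^\lambda\ \text{ in (T)},\qquad b_\lambda=\chi^\lambda(\iota)/f^\lambda\ \text{ in (M)}.$$
It also gives $\sum_\lambda|s_\lambda(N)|^2=\binom{m+|N|^2-1}m\le m^{C}$.

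We use three published facts.

1. For fixed $r$, $|\chi^\lambda(r^{m/r})|\le C\sqrt m\,(f^\lambda)^{1/r}$ [FL].
2. For every $B$ there is $K$ such that $\sum(f^\lambda)^{-1/6}=O(m^{-B})$, where the sum is over $\lambda$ with $\lambda_1,\lambda_1'<m-K$ ([Gam], following [LS]).
3. For fixed $\mu\vdash k$ and large $m$, the character $\chi^{(m-k,\mu)}$ is a fixed polynomial in the cycle counts. It has weighted degree $k$ when the number of $i$-cycles has weight $i$. Moreover $f^{(m-k,\mu)}\asymp m^k$ [Mac, §I.7].

By facts 1 and 2, the partitions with $\lambda_1,\lambda_1'<m-K$ contribute $O(m^{-3})$ for a suitable $K$. If $\lambda_1=m-k$ with $1\le k\le K$, fact 3 gives $b_\lambda=O(m^{-1/6})$, and the product formula gives $s_\lambda(N)=O(m^{\operatorname{Re}N-1})$. Conjugate partitions are handled by $s_{\lambda'}(N)=s_\lambda(-N)$, which holds because $m$ is even.

The trivial and sign representations remain. They give
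$$\frac{Z_n}{w_n}=\Big(\frac{m^{N-1}}{\Gamma(N)}\Big)^p+(-1)^n\Big(\frac{m^{-N-1}}{\Gamma(-N)}\Big)^p+O\big(m^{p(|\operatorname{Re}N|-1)-1/6}\big).\tag{18}$$

**Connectedness.** Let $u_n=w_nn^{p(|\operatorname{Re}N|-1)}$, so that $Z_n=O(u_n)$. For $k\le n/2$ we have $u_ku_{n-k}/u_n\le Ck^C/\binom nk$. Hence $\sum_{k=1}^{n-1}u_ku_{n-k}=O(u_n/n)$. The exponential formula gives
$$Z_n^\circ=Z_n-\sum_{k=1}^{n-1}\frac kn\,Z_k^\circ Z_{n-k}.$$
Induction yields $Z_n^\circ=O(u_n)$, and then $Z_n^\circ-Z_n=O(u_n/n)$. So (18) also holds for $Z_n^\circ$.

**Coefficients.** Put $L=p\log m$ and $j=v-p$, so that $0\le j=O(L)$. Since $v\equiv n\pmod2$, the two main terms of (18) contribute equally to the coefficient of $N^v$. Write $\Gamma(1+N)^{-p}=\sum_ie_iN^i$, an entire function. Each contribution is $m^{-p}$ times
$$[N^j]\frac{e^{LN}}{\Gamma(1+N)^p}=\frac{L^j}{j!}\sum_ie_i\frac{j(j-1)\cdots(j-i+1)}{L^i}\sim\frac{L^j}{j!\,\Gamma(1+j/L)^p},$$
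by dominated convergence. Cauchy's estimate on the circle $|N|=(j+1)/L$ shows that the error term of (18) has relative size $O(L^pm^{-1/6})$. Therefore
$$m\,[N^v]Z_n^\circ\sim\frac{2m^{1-p}\,w_n\,L^j}{j!\;\Gamma(1+j/L)^p},$$
which is Theorem 3. ∎
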